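\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\E{\mathbb E}
\def\one{\mathbf 1}
\def\an{\mathfrak a_n}
\def\Ln{\mathcal L_n}

\begin{document}

\title[Mixing expansions in infinite horizon]{Mixing expansions in infinite measure: the periodic Sinai billiard with infinite horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sinai billiard, Lorentz process, infinite horizon, local limit theorem, decorrelation, mixing, infinite measure}
\subjclass[2020]{Primary: 37A25, 37C83}
\begin{abstract}
We establish an asymptotic expansion for the correlations of the $\mathbb Z^2$-periodic Sinai billiard with infinite horizon. It involves the infinitely many powers $n^{-1},n^{-5/4},n^{-11/8},\dots$, whose exponents accumulate at $-3/2$. Each of these powers is present for every table and comes with an explicit logarithmic expansion of every order. We also identify the generic decorrelation rates of observables with null integrals: $(n\log n)^{-2}$ when both integrals vanish, and $\log\log n/(n^2\log n)$ when only one does.
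\end{abstract}
\maketitle

\section*{Introduction}
Let $T$ be a transformation of a space $M$ preserving an infinite measure $\nu$. For localized observables $f,g$, the correlations
$$C_n(f,g):=\int_M f.g\circ T^n\,d\nu$$
usually tend to $0$, and the quantitative study of mixing asks how they do so. We consider this question for the collision map of the $\ZZ^2$-periodic Sinai billiard.

When the horizon is finite, P\`ene \cite{P} proved for smooth observables that
$$C_n(f,g)=\sum_{m=0}^{K-1}\frac{c_m(f,g)}{n^{1+m}}+o(n^{-K})\qquad\text{for every }K.$$
The flow was then treated in \cite{DNP}. When the horizon is infinite, she obtained only the leading term, of order $(n\log n)^{-1}$, building on the work of Sz\'asz and Varj\'u \cite{SV}. The most precise estimate known to us is due to P\`ene and Terhesiu \cite{PT}. For obstacles that are $C^4$ where they touch the corridors, it reads
$$C_n(f,g)=\frac{\Phi(0)}{n\log(n\log n)}\int_Mf\,d\nu\int_Mg\,d\nu+O\Big(\frac1{n\log^2n}\Big),$$
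with an explicit $\Phi(0)>0$. They also found exact rates for coboundaries and for some other special observables with null integral. For general observables with null integral, their bound is $O(n^{-3/2}(\log n)^{-5/2})$. Local large deviations and first order mixing of the flow are established in \cite{MPT,PT2}. A mixing expansion has been regarded as out of reach (see the introduction of \cite{P2}), because the perturbed transfer operators are not twice differentiable.

The purpose of this paper is to prove such an expansion, for $C^3$ obstacles. It takes the form
$$C_n(f,g)=\int_Mf\,d\nu\int_Mg\,d\nu\sum_{0\le k\le\lceil\log_2\log n\rceil}I_{k,n}+O(n^{-3/2}\log^3n).$$
The $I_{k,n}$ are explicit integrals, each having an expansion of every order on a logarithmic scale. We have $I_{0,n}\sim\Phi(0)/(n\log n)$ and, for $k\ge1$,
$$I_{k,n}\sim b_k\,n^{-\frac32+2^{-k-1}}(\log n)^{-\frac52+2^{-k-1}},\qquad b_k>0 .$$
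Thus the structure of the finite horizon expansion does not survive. For every table, infinitely many powers of $n$ appear before $n^{-3/2}$ is reached. For observables with null integrals we obtain the rates
$$\frac1{(n\log n)^{2}}\qquad\text{and}\qquad\frac{\log\log n}{n^2\log n},$$
with explicit constants, according to whether two integrals vanish or only one.

These phenomena have a common origin. A flight of length $m$ is typically followed by flights of lengths about $m^{1/2},m^{1/4},\dots$ in the same corridor, and this cascade lasts about $\log_2\log m$ collisions. The cascade is well known, and upper bounds for it are a key tool in \cite{SV,CD}. We need its law, and we show that it is very close to that of an explicit Markov chain. Series of exceptional collisions play a related role for the stadium \cite{BG}. The Lambert scale used below, and a first corridor-dependent correction to the Gaussian, were proposed in \cite{Z} on the basis of a L\'evy walk model.

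Section \ref{sec:main} presents the model and the results. Section \ref{sec:young} contains the spectral reduction and the key idea. In Section \ref{sec:flights} we study the cascade, and in Section \ref{sec:eigen} we deduce expansions of the dominating eigenelements. The main results are proved in Section \ref{sec:proofs}. The integrals $I_{k,n}$ are evaluated in Appendix \ref{sec:app}.

\section{Main results for $\ZZ^2$-periodic Sinai billiards}\label{sec:main}
Let $O_1,\dots,O_I$ be bounded convex open sets with $C^3$ boundaries of non null curvature. We suppose that their translates by $\ZZ^2$ have pairwise disjoint closures, and we set $\mathfrak p:=\sum_i|\partial O_i|$. The space $M$ consists of the reflected unit vectors $(q,\vec v)$ based on these translates, and $T$ is the collision map. It preserves $d\nu=\cos\varphi\,dr\,d\varphi/(2\mathfrak p)$, where $r$ is the arclength and $\varphi$ the angle with the normal.

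The cell $\mathcal C_\ell$ is the set of vectors based on $\bigcup_i(\partial O_i+\ell)$. The system $(M,\nu,T)$ is the $\ZZ^2$-extension of the Sinai billiard $(\bar M=\mathcal C_0,\bar\mu,\bar T)$ by the cell change function $\kappa$. We write $\E$ for expectations (with respect to $\bar\mu$ for functions on $\bar M$), and
$$\kappa_j:=\kappa\circ\bar T^j,\qquad S_n:=\kappa_0+\dots+\kappa_{n-1}.$$
For matrices, $A*B:=\sum_{i,j}A_{ij}B_{ij}$.

We use the same observables as \cite{P}. Let $\mathcal S_0$ be the set of tangent vectors, and let $\mathcal Z_{-k}^k$ be the partition of $\bar M\setminus\bigcup_{|j|\le k}\bar T^{-j}\mathcal S_0$ into connected components. Fix $\xi\in(0,1)$. A function $u:\bar M\to\CC$ is {\bf dynamically Lipschitz} if
$$\|u\|:=\|u\|_\infty+\sup_{k\ge0}\ \sup_{A\in\mathcal Z_{-k}^k}\ \sup_{x,y\in A}\xi^{-k}|u(x)-u(y)|<\infty .$$
For $f:M\to\CC$ we set $f_\ell(q,\vec v):=f(q+\ell,\vec v)$ on $\bar M$, and
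$$\bar f:=\sum_{\ell}f_\ell,\qquad\|f\|_{[s]}:=\sum_{\ell\in\ZZ^2}(1+|\ell|)^s\|f_\ell\|.$$

A {\bf corridor} is a maximal open strip meeting no obstacle. There are finitely many corridors modulo $\ZZ^2$. As in \cite{P,PT}, {\bf we assume throughout that their directions span $\RR^2$}. A {\bf passage} $c$ consists of a corridor modulo $\ZZ^2$, a unit vector $e_c$ along it, and one of its two sides, called the arrival side. Each corridor gives four passages. We write $d_c$ for the width, $w_c$ for the primitive vector of $\ZZ^2$ in the direction $e_c$, and $c^*$ for the passage obtained by changing the arrival side. Set
$$\sigma_c:=\frac{|w_c|d_c^2}{4\mathfrak p},\qquad\Sigma_\infty^2:=\sum_c\sigma_c\,e_c^{\otimes2},\qquad\Phi(0):=\frac1{2\pi\sqrt{\det\Sigma^2_\infty}}.$$
The matrix $\Sigma_\infty^2$ is normalized as in \cite{PT}, and we denote its inverse by $\Sigma_\infty^{-2}$. With $\gamma_{\rm E}$ the Euler constant, we define
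\begin{align*}
D&:=\lim_{R\to\infty}\Big(\E[\kappa^{\otimes2};|\kappa|\le R]-2\Sigma_\infty^2\log R\Big)+(3-2\gamma_{\rm E})\Sigma_\infty^2+\sum_{j\ne0}\E[\kappa\otimes\kappa_j],\\
\Psi(t)&:=\sum_c\sigma_c(t\cdot e_c)^2\log\frac1{|t\cdot e_c|}+\frac12D*t^{\otimes2}.
\end{align*}
The convergence of the limit and of the series is checked below.

Let $x_0<x_1<\dots<x_r=x_0+|w_c|$ be the abscissae, in the direction $e_c$, of consecutive tangency points on the arrival side of $c$. Let $a_i:=x_i-x_{i-1}$, and let $K_i$ be the curvature at $x_i$. For $X$ uniform on $[x_0,x_r]$, define the random variable
$$\zeta_c:=8K_i(x_i-X)\quad\text{if }x_{i-1}<X<x_i .$$
It has a bounded density, and for $s<1$,
$$\E[\zeta_c^{-s}]=\frac1{(1-s)|w_c|}\sum_{i=1}^r(8K_i)^{-s}a_i^{1-s}.$$
With $c_j=c$ for odd $j$ and $c_j=c^*$ for even $j$, we set, for $k\ge1$,
\begin{gather*}
\gamma_{c,k}:=\prod_{j=1}^k\E\big[\zeta_{c_j}^{-2^{j-k-1}}\big],\qquad
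G(\varepsilon):=\int_0^\infty\frac{s-\sin s}{s^{3-\varepsilon}}\,ds=\frac{\Gamma(\varepsilon)\sin(\pi\varepsilon/2)}{(1-\varepsilon)(2-\varepsilon)},\\
\beta_k(t):=\frac{G(2^{-k})}{\mathfrak p}\sum_c|w_c|\,\gamma_{c,k}\,|d_c\,t\cdot e_c|^{3-2^{-k}}.
\end{gather*}
The numbers $\gamma_{c,k}$ and $G(2^{-k})$ are positive. They are bounded uniformly in $k$, since $\E[\zeta_c^{-s}]=1+O(s)$ on $[0,1/2]$.

Finally, fix $b>0$ small enough that $\Psi(t)\asymp|t|^2\log(1/|t|)$ for $|t|\le b$, and put
$$I_{0,n}(h):=\frac1{(2\pi)^2}\int_{|t|\le b}h(t)e^{-n\Psi(t)}\,dt,\qquad I_{k,n}(h):=n\,I_{0,n}(h\beta_k)\quad(k\ge1).$$
Decreasing $b$ changes these integrals by exponentially small amounts. We write $k_n:=\lceil\log_2\log n\rceil$.

\subsection{Observables with non null integrals}
\begin{theorem}\label{MAIN}
If $\|f\|_{[1]}+\|g\|_{[1]}<\infty$, then
$$C_n(f,g)=\int_Mf\,d\nu\int_Mg\,d\nu\ \sum_{k=0}^{k_n}I_{k,n}(1)+O(n^{-3/2}\log^3n).$$
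Moreover, for dynamically Lipschitz $u,v$ on $\bar M$, uniformly in $\ell\in\ZZ^2$,
$$\E[u\,\one_{\{S_n=\ell\}}\,v\circ\bar T^n]=\E[u]\,\E[v]\sum_{k=0}^{k_n}I_{k,n}(e^{-it\cdot\ell})+O\big(\|u\|\|v\|\,n^{-3/2}\log^3n\big).$$
\end{theorem}
Each term can be expanded to every order. For $n\ge3$, let $\Ln>1$ solve $\Ln=\log(n\Ln)$, so that $\Ln=\log n+\log\log n+o(1)$. Set $\an:=\sqrt{n\Ln}$, and let $Z$ be a centered Gaussian vector with variance matrix $\Sigma_\infty^{-2}$.
\begin{proposition}\label{integrals}
If $h$ is continuous and positively homogeneous of degree $s\ge0$, then for every $J\ge1$,
$$I_{0,n}(h)=\frac{\Phi(0)}{\an^{2+s}}\left(\sum_{j=0}^{J-1}\frac{(-1)^j}{j!\,\Ln^j}\,\E\big[h(Z)\Psi(Z)^j\big]+O(\Ln^{-J})\right).$$
\end{proposition}
\begin{corollary}\label{coro}
Under the assumptions of Theorem \ref{MAIN}, if $\int_Mf\,d\nu\int_Mg\,d\nu\ne0$, then for every $K\ge1$,
$$\frac{C_n(f,g)}{\int_Mf\,d\nu\int_Mg\,d\nu}-\sum_{k=0}^{K-1}I_{k,n}(1)\sim\Phi(0)\,\E[\beta_K(Z)]\;n^{-\frac32+2^{-K-1}}(\log n)^{-\frac52+2^{-K-1}},$$
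and $\E[\beta_K(Z)]>0$.
\end{corollary}
In particular, the first correction to $I_{0,n}(1)$ has exact order $n^{-5/4}(\log n)^{-9/4}$. For example, for a single disc of radius $\rho\in(\sqrt2/4,1/2)$,
$$\beta_1(t)=\frac{4(1-2\rho)^{5/2}}{3\sqrt{\pi\rho}}\big(|t_1|^{5/2}+|t_2|^{5/2}\big).$$

\subsection{Observables with null integrals}
The following vectors are those of \cite{P}:
$$\mathfrak B_1^+(f):=\sum_\ell\ell\,\E[f_\ell]+\sum_{j\ge0}\E[\bar f\kappa_j],\qquad\mathfrak B_1^-(g):=\sum_\ell\ell\,\E[g_\ell]-\sum_{j\le-1}\E[\bar g\kappa_j].$$
\begin{theorem}\label{MAIN00}
Assume $\|f\|_{[2]}+\|g\|_{[2]}<\infty$ and $\int_Mf\,d\nu=\int_Mg\,d\nu=0$. Let $h(t):=(t\cdot\mathfrak B_1^+(f))(t\cdot\mathfrak B_1^-(g))$. Then
$$C_n(f,g)=\sum_{k=0}^{k_n}I_{k,n}(h)+O(n^{-5/2}\log^3n).$$
In particular,
$$(n\log n)^2\,C_n(f,g)\longrightarrow\Phi(0)\,\Sigma_\infty^{-2}*\big(\mathfrak B_1^+(f)\otimes\mathfrak B_1^-(g)\big).$$
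\end{theorem}
When only one integral vanishes, the leading term depends on the values of the observable at finitely many points. Let $\mathcal T$ be the finite set of tangent vectors $x=(q,\vec v_x)\in\bar M$ lying along a side of a corridor. Let $d_x$ be the width of this corridor, and let $\tau_x$ be the distance from $q$ to the next tangency point in the direction $\vec v_x$. Set
$$\Sigma^+(u):=\frac1{4\mathfrak p}\sum_{x\in\mathcal T}d_x^2\,\tau_x\,u(x)\,\vec v_x^{\,\otimes2},\qquad\text{so that }\Sigma^+(\one)=\Sigma_\infty^2.$$
\begin{theorem}\label{MAIN01}
Assume $\|f\|_{[2]}+\|g\|_{[2]}<\infty$ and $\int_Mf\,d\nu=0$. Assume also that $\bar f$ is H\"older continuous, for the usual metric, at each point of $\mathcal T$. Then
$$C_n(f,g)=-\frac{\Phi(0)}{2\log2}\,\big(\Sigma_\infty^{-2}*\Sigma^+(\bar f)\big)\int_Mg\,d\nu\ \frac{\log\log n}{n^2\log n}+O\Big(\frac1{n^2\log n}\Big).$$
\end{theorem}
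The constant is non null, for instance, for $f=(\frac\pi4-\cos\varphi)\one_{\mathcal C_0}$ and $g=\one_{\mathcal C_0}$. The roles of $f$ and $g$ can be exchanged by time reversal.
\begin{remark}
Our expansions stop at the accumulation point of the exponents. We do not describe the terms of order $n^{-3/2}$ and beyond in Theorem \ref{MAIN}, and we have not optimized the power of $\log n$ in the remainders.
\end{remark}

\section{Young towers and key ideas}\label{sec:young}
From now on, $C>0$ and $\eta\in(0,1)$ denote constants that may increase from line to line. Let $\iota:(r,\varphi)\mapsto(r,-\varphi)$ be the time reversal. It preserves $\bar\mu$ and $\|\cdot\|$, and
\begin{equation}\label{reversal}
\kappa_j\circ(\iota\circ\bar T)=-\kappa_{-j},\qquad\bar T^{-j}\circ(\iota\circ\bar T)=\iota\circ\bar T^{j+1}.
\end{equation}
In particular, $\kappa$ and $S_n$ have symmetric laws. We set
$$F_n(t;u,v):=\E[u\,e^{it\cdot S_n}\,v\circ\bar T^n].$$

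We use two facts about the quotient Young tower $(\hat M,\hat\mu,\hat T)$ of \cite{Y,Ch} and its perturbed transfer operators $\hat P_t$, which act on the Young space $\mathcal B\hookrightarrow L^1(\hat\mu)$.
\begin{itemize}
\item[(Y1)] (\cite{SV}; see \cite[Section 5]{P}.) Let $b$ be small enough. For $|t|\le b$ we have $\hat P_t^n=\lambda_t^n\Pi_t+O(\eta^n)$ in $\mathcal L(\mathcal B,L^1)$. The $\Pi_t$ have rank one and are uniformly bounded, $|\lambda_t|\le1$, and $\lambda_t\to1$ as $t\to0$. For the other $t\in[-\pi,\pi]^2$, we have $\hat P_t^n=O(\eta^n)$.
\item[(Y2)] (\cite[Proposition 3.2]{P}.) If $u,v$ are $\mathcal Z_{-k}^k$-measurable, then $F_n(t;u,v)=\E_{\hat\mu}[V_t\,\hat P_t^{n-2k}U_t]$ for all $n\ge2k$. Here $U_t$ and $V_t$ depend linearly on $u$ and $v$ respectively, with $\|U_t\|_{\mathcal B}\le C\|u\|_\infty$ and $\|V_t\|_\infty\le\|v\|_\infty$.
\end{itemize}
\begin{proposition}\label{spectral}
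For $b$ small enough and $|t|\le b$, there are uniformly bounded bilinear forms $A_t$ on dynamically Lipschitz functions such that
\begin{gather}
F_n(t;u,v)=\lambda_t^nA_t(u,v)+O(\eta^n\|u\|\|v\|),\label{FA}\\
A_t(u,v)\,A_t(\one,\one)=A_t(u,\one)\,A_t(\one,v).\label{rankone}
\end{gather}
The function $\lambda$ is real and even. For the other $t\in[-\pi,\pi]^2$, we have $F_n(t;u,v)=O(\eta^n\|u\|\|v\|)$.
\end{proposition}
\begin{proof}
Assume $\|u\|,\|v\|\le1$. Replace $u,v$ by their conditional expectations given $\mathcal Z_{-k}^k$, with $k=\lfloor n/4\rfloor$. This changes $F_n$ and $F_{n+1}$ by $O(\xi^k)$. Then (Y1) and (Y2) give the last assertion. For $|t|\le b$ they give $\eta_1<1$ such that
\begin{gather*}
F_{n+1}(t;u,v)-\lambda_tF_n(t;u,v)=O(\eta_1^n),\\
F_n(t;u,v)F_n(t;\one,\one)-F_n(t;u,\one)F_n(t;\one,v)=O(\eta_1^n),
\end{gather*}
the second because $\Pi_t$ has rank one. Decrease $b$ so that $|\lambda_t|\ge\eta_1^{1/3}$. Then $A_t:=\lim_n\lambda_t^{-n}F_n(t;\cdot,\cdot)$ exists and satisfies \eqref{FA} and \eqref{rankone}.

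Taking a fixed large $n$ in \eqref{FA} shows that $A_t(\one,\one)\ne0$ for small $t$. Hence $\lambda_t=\lim_nF_{n+1}(t;\one,\one)/F_n(t;\one,\one)$, which is real and even.
\end{proof}
Put $f^t:=\sum_\ell e^{it\cdot\ell}f_\ell$. Since $C_n(f,g)=\sum_{\ell,\ell'}\E[f_\ell\one_{\{S_n=\ell'-\ell\}}g_{\ell'}\circ\bar T^n]$, Fourier inversion gives
\begin{equation}\label{key}
C_n(f,g)=\frac1{(2\pi)^2}\int_{|t|\le b}\lambda_t^nA_t(f^t,g^{-t})\,dt+O(\eta^n\|f\|_{[0]}\|g\|_{[0]}).
\end{equation}
We will not differentiate the operators $\hat P_t$. By \eqref{FA}, $\lambda_t$ and $A_t$ are determined, up to any power of $|t|$, by $O(\log(1/|t|))$ consecutive flights. On such a short window we expand $e^{it\cdot S_n}$ in products of the variables $e^{it\cdot\kappa_j}-1$. Products of three factors turn out to be negligible, and products of two factors can be computed from the cascade.

\section{Long flights in a corridor}\label{sec:flights}
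\subsection{Unstable curves}
We need three classical facts from \cite{CM}, all valid in infinite horizon. Consider a finite measure $\mathcal G=\sum_W\nu_W$ carried by homogeneous unstable curves with regular densities (an unnormalized standard family). Set $\mathsf Z(\mathcal G):=\sum_W\nu_W(W)/|W|$. Each density is comparable to its average $\nu_W(W)/|W|$.
\begin{itemize}
\item[(H1)] (Growth lemma, \cite[Theorem 5.52 and Section 7.4]{CM}.) For $j\ge0$, $\bar T^j_*\mathcal G$ is again such a family, and $\mathsf Z(\bar T^j_*\mathcal G)\le C\mathsf Z(\mathcal G)$.
\item[(H2)] (Equidistribution, \cite[Theorem 7.31]{CM}, with the growth lemma.) If $\E[u]=0$, then $|\int u\circ\bar T^j\,d\mathcal G|\le C\mathsf Z(\mathcal G)\eta^j\|u\|$.
\item[(H3)] (\cite[Theorem 7.41]{CM}.) If $0\le i\le j$ and $\E[u_3]=0$, then
$$|\E[u_1\,(u_2\circ\bar T^i)\,(u_3\circ\bar T^j)]|\le C\eta^{j-i}\|u_1\|\|u_2\|\|u_3\|.$$
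\end{itemize}
We call {\bf u-curve} a smooth arc in $\bar M$ obtained from a family of parallel rays after one or more reflections. These arcs are unstable curves with uniformly bounded curvature, and they need not be homogeneous. The direction $\omega$ of the velocity is a monotone parameter on any unstable curve, and $|d\omega|$ is comparable to arclength. We write $m_W$ for the measure $|d\omega|$ on $W$, which we do not normalize.
\begin{lemma}\label{curves}
For every u-curve $W$, every $j\ge0$, every $R\ge2$ and every centered $u$,
$$\int\min(|\kappa_j|,R)\,dm_W\le C\log R,\qquad\Big|\int u\circ\bar T^j\,dm_W\Big|\le C\eta^j\|u\|.$$
\end{lemma}
\begin{proof}
The map $\bar T$ expands $W$ by a factor comparable to $\tau/\cos\varphi'$, where $\tau$ is the flight length and $\varphi'$ the next reflection angle. For each integer $m\ge1$, boundedly many smooth pieces of $\bar TW$ have $m-1\le\tau<m$, and $\cos\varphi'=O(m^{-1/2})$ on them \cite[Section 4.10]{CM}. Cut these pieces by the homogeneity strips $\cos\varphi'\asymp k^{-2}$. The distortion bounds \cite[Lemma 5.27]{CM} require homogeneity of the image only. Hence $\bar T_*m_W$ is a standard family, with
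$$\mathsf Z(\bar T_*m_W)\le C\sum_{m\ge1}\ \sum_{k\ge m^{1/4}/C}\frac1{mk^2}\le C.$$
The second estimate now follows from (H2).

If $|\kappa|>y$, then $\omega$ is within $C/y$ of a corridor direction. So $\{|\kappa|>y\}$ meets any unstable curve in a set of length $O(1/y)$. With (H1), this gives $m_W(|\kappa_j|>y)\le C/y$ for all $j\ge0$. It remains to integrate over $y\le R$.
\end{proof}

\subsection{Beams}
Fix a passage $c$, whose index we often drop. Choose coordinates in which the corridor is $\{0<y<d\}$, the arrival side is $\{y=0\}$, and $e=(1,0)$. Fix a small $\theta_0>0$. A vector is {\bf of type $c$ with angle $\theta\in(0,\theta_0]$} if, up to translation by $\ZZ^2$, its flight crosses this corridor with velocity $(\cos\theta,-\sin\theta)$. We denote by $X$ the abscissa at which this flight meets $\{y=0\}$.

Such a flight ends before passing below the next tangency point, and the same holds backwards. So both of its ends are within $O(\theta)$ of the sides, and $\cos\varphi=O(\sqrt\theta)$ at both ends. All sufficiently long flights are of this kind. Define $Y:=(d_c/\theta)e_c$ on vectors of type $c$, and $Y:=0$ on vectors of no type. Then
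\begin{equation}\label{kappaY}
\kappa=Y+O(1).
\end{equation}

The {\bf flat beam} $B_{c,\theta}$ is the law of the vector of type $c$ and angle $\theta$ when $X$ is uniform on $[x_0,x_r]$. By invariance of the Liouville measure, the restriction of $\bar\mu$ to the vectors of type $c$ is
\begin{equation}\label{disint}
\frac{|w_c|}{2\mathfrak p}\int_0^{\theta_0}B_{c,\theta}\,\sin\theta\,d\theta .
\end{equation}

Along a u-curve made of vectors of type $c$, the rays diverge, and $\sin\theta\,|dX|=(d/\theta+O(1))|d\theta|+\cos\varphi\,|dr|$. Therefore
\begin{equation}\label{dX}
dX/d\theta=-d\,\theta^{-2}(1+O(\theta)).
\end{equation}
If $X$ runs exactly over $[x_0,x_r]$ (up to translation) along such a curve $V$, we call $m_V/m_V(V)$ a {\bf curved beam} of type $c$. The angle of a beam is the largest angle of its vectors. In any beam of angle $\theta$, flat or curved, the angles vary by $O(\theta^2)$ and $X$ has density $(1+O(\theta))/|w|$.

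\begin{lemma}\label{reflection}
Let $B$ be a beam of type $c$ and angle $\theta$. Then $\bar T_*B$ is carried by u-curves $W_0,\dots,W_r$, where $W_i$ lies within $O(\sqrt\theta)$ of the tangent vector $(x_i,e)$. Parametrize them by the angle $\alpha$ from $e$ to the outgoing velocity.
\begin{itemize}
\item On $W_0$, we have $\alpha=O(\theta)$ and the density of $\bar T_*B$ is $O(1)$.
\item For $i\ge1$, $W_i$ has mass $a_i/|w|+O(\theta)$, and $\alpha$ runs from $O(\theta)$ to $\alpha_i+O(\theta)$, where $\alpha_i:=\sqrt{8K_ia_i\theta}$. The density is
$$\pi_i(\alpha)+O(1),\qquad\pi_i(\alpha):=\frac\alpha{4K_i|w|\theta}.$$
\end{itemize}
\end{lemma}
\begin{proof}
A ray with $X\in[x_{i-1},x_i]$ hits the obstacle tangent at $x_{i-1}$ if $X$ is below a threshold $x_{i-1}+O(\theta)$, which corresponds to a grazing collision. Otherwise it hits the obstacle tangent at $x_i$. This gives the curves $W_i$ and their masses.

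Parametrize the obstacle tangent at $x_i$ by its slope angle $\phi$. Then $q(0)=(x_i,0)$ and $q'(\phi)=-(\cos\phi,\sin\phi)/K(\phi)$, where the curvature $K$ is $C^1$. Let $\tilde\theta=\theta+O(\theta^2)$ be the angle of the ray. It hits $q=(q_1,q_2)$ when
\begin{equation}\label{hit}
(q_1(\phi)-X)\sin\tilde\theta+q_2(\phi)\cos\tilde\theta=0,
\end{equation}
and then $\alpha=2\phi+\tilde\theta$.

We have $-\tilde\theta\le\phi\le C\sqrt\theta$, with $\phi\le0$ when $X\ge x_i$ and $\phi=0$ when $X=x_i$. By \eqref{hit}, $\phi^2=2K_i\theta(x_i-X)+O(\theta^{3/2})$. These facts give the ranges of $\alpha$.

Now differentiate \eqref{hit}, using $d\tilde\theta=O(\theta^2)\,dX$. We get
$$\frac{\sin(\phi+\tilde\theta)}{K(\phi)}\,d\phi=-\theta(1+O(\theta))\,dX.$$
Since $d\alpha=2\,d\phi+d\tilde\theta$ and $|\alpha|\le C\sqrt\theta$, it follows that
\begin{equation}\label{density}
\Big|\frac{dX}{d\alpha}\Big|=\frac{\sin((\alpha+\tilde\theta)/2)}{2K(\phi)\sin\theta}(1+O(\theta))=\frac\alpha{4K_i\theta}+O(1).\qedhere
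\end{equation}
\end{proof}
The density of $\bar T_*B$ is thus $O(\theta^{-1/2})$, and Lemma \ref{curves} gives
\begin{equation}\label{crude}
\int\min(|\kappa_j|,R)\,dB\le C\theta^{-1/2}\log R\qquad(j\ge1,\ R\ge2).
\end{equation}
Moreover, for centered $u$,
\begin{equation}\label{equi}
\Big|\int u\circ\bar T^j\,dB\Big|\le C\theta^{-2}\eta^j\|u\|\qquad(j\ge0).
\end{equation}
For a curved beam, this is Lemma \ref{curves}, since $m_V(V)\asymp\theta^2$. For a flat beam, the factor $1+O(\theta)$ in \eqref{density} equals $1$. The density of $\bar T_*B$ then has supremum and total variation $O(1/\theta)$. We write it as a superposition of indicator functions of subarcs and apply Lemma \ref{curves} to each of them.

\begin{lemma}\label{decomp}
There is $\theta_1>0$ such that every beam $B$ of type $c$ and angle $\theta\le\theta_1$ satisfies
$$\bar T_*B=\sum_sp_sB_s+\varrho .$$
Here $p_s\ge0$, the $B_s$ are curved beams of type $c^*$ with angles $\theta_s\in[2\theta,C\sqrt\theta]$, and $\varrho$ is a positive measure. For all $R\ge2$ and $j\ge0$:
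\begin{itemize}
\item[(i)] $\varrho(\bar M)\le C\sqrt\theta$ and $\int\min(|\kappa_j|,R)\,d\varrho\le C\log R$;
\item[(ii)] $\sum_sp_s|\log(\theta_s/\sqrt\theta)|\le C$;
\item[(iii)] if $|g(\alpha)|\le\min(R,1/\alpha)$ and $|g(\alpha)-g(\alpha')|\le|1/\alpha-1/\alpha'|$ on $(0,1]$, then
$$\Big|\sum_sp_s\,g(\theta_s)-\E\big[g(\sqrt{\theta\zeta_c})\big]\Big|\le C\log R .$$
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\theta_1$ so that all the angles $\alpha$ are at most $\theta_0$. A vector of $W_i$ with $\alpha\ge2\theta$ has $\alpha>2\phi>0$ and is based at depth $O(\phi^2)$. It enters the corridor after a distance $O(\phi)$, so it is of type $c^*$ with angle $\alpha$.

Cut this part of $W_i$ according to the periods of the opposite side. By \eqref{dX}, we obtain curved beams $B_s$ on which $\alpha$ runs over intervals $J_s$ with $|J_s|\asymp\theta_s^2$. At most two incomplete arcs remain on each $W_i$. Let $p_s/|J_s|$ be the infimum of the density of $\bar T_*B$ on the arc carrying $B_s$. The oscillation of $\pi_i$ on $J_s$ is $O(\theta_s^2/\theta)=O(1)$. Hence $p_s/|J_s|=\pi_i+O(1)$ on $J_s$.

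Consequently the remainder $\varrho$ has density $O(1)$ on $W_0,\dots,W_r$, except on the upper incomplete arcs. On such an arc $V$, we have $\alpha\asymp\sqrt\theta$ and $m_V(V)=O(\theta)$, and the density is $O(\theta^{-1/2})$. This proves the bound on the mass.

The part of $\varrho$ with density $O(1)$ satisfies the second bound of (i) by Lemma \ref{curves}. For an arc $V$ as above, $\int|\kappa|\,dm_V=O(\sqrt\theta)$. Also, \eqref{dX} and \eqref{density}, applied to $V$, show that $\bar T_*m_V$ has density $O(\alpha^{3/2})$ on boundedly many u-curves. So $\int\min(|\kappa_j|,R)\,dm_V\le C\sqrt\theta\log R$ for all $j\ge0$. This completes the proof of (i).

The function $\tilde\pi:=\sum_sp_s|J_s|^{-1}\one_{J_s}$ is $O(\theta^{-1/2})$ and is supported in $[0,C\sqrt\theta]$. This gives (ii).

For (iii), note that $g$ oscillates by $O(1)$ on each $J_s$, so $\sum_sp_sg(\theta_s)=\int g\tilde\pi+O(1)$. The density of $\sqrt{\theta\zeta_c}$ is $\sum_i\pi_i\one_{(0,\alpha_i)}$. It differs from $\tilde\pi$ by $O(1)$, except on $r$ intervals of length $O(\theta)$. On these intervals, both the difference and $g$ are $O(\theta^{-1/2})$. The total error is therefore $O(1+\int_0^1\min(R,1/\alpha)\,d\alpha)=O(\log R)$.
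\end{proof}

\subsection{Approximation by a Markov chain}
Given $c$ and $\theta\in(0,1]$, define
$$\Theta_0:=\theta,\qquad\Theta_j:=\sqrt{\Theta_{j-1}\zeta^{(j)}},$$
where the $\zeta^{(j)}$ are independent and $\zeta^{(j)}$ has the law of $\zeta_{c_j}$. Then $\Theta_j$ is the product of $\theta^{2^{-j}}$ and of a variable whose law does not depend on $\theta$. For $j\ge1$,
\begin{equation}\label{chain}
\E[\Theta_j^{-1}]=\gamma_{c,j}\,\theta^{-2^{-j}},\qquad\mathbb P(\Theta_j^{-1}>y)\le Cy^{-2}\,\E[\Theta_{j-1}^{-1}]\le\frac C{\theta y^2}.
\end{equation}
The second estimate holds because $\zeta^{(j)}$ has a bounded density.

\begin{proposition}\label{cascade}
Let $R\ge2$, and let $H:\RR^2\to[-R,R]$ be $1$-Lipschitz with $H(0)=0$. For every beam $B$ of type $c$ and angle $\theta$, and every $j\ge0$,
$$\Big|\int H(\kappa_j)\,dB-\E\big[H(d_ce_c/\Theta_j)\big]\Big|\le C(j+1)\log R .$$
\end{proposition}
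\begin{proof}
Let $\Delta_j$ be the supremum of the left hand side over all beams. By \eqref{kappaY}, $\Delta_0\le C$. Let $j\ge1$. If $\theta>\theta_1$, both terms are $O(\log R)$ by \eqref{crude} and \eqref{chain}.

If $\theta\le\theta_1$, let $g(\alpha):=\E[H(d_ce_c/\Theta_{j-1})]$ for the chain of type $c^*$ started from $\alpha$. By the product form of $\Theta_{j-1}$ and the boundedness of the $\gamma_{c,k}$, the function $g/C$ satisfies the assumptions of Lemma \ref{decomp}(iii), with $C$ independent of $j$. Since $\sum_sp_s\le1$, Lemma \ref{decomp}(i) gives
$$\Big|\int H(\kappa_j)\,dB-\sum_sp_sg(\theta_s)\Big|\le\Delta_{j-1}+C\log R .$$
Moreover $\E[g(\sqrt{\theta\zeta_c})]=\E[H(d_ce_c/\Theta_j)]$. Hence $\Delta_j\le\Delta_{j-1}+C\log R$ by Lemma \ref{decomp}(iii).
\end{proof}

\begin{corollary}\label{moments}
For $j\ne0$ and $R\ge2$,
\begin{align}
\E\big[|\kappa||\kappa_j|\,;\ \max(|\kappa|,|\kappa_j|)>R\big]&\le CR^{-1/2}\log R,\label{M1}\\
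\E\big[|\kappa||\kappa_j|^2\,;\ |\kappa_j|\le|\kappa|\le R\big]&\le C|j|\log^2R.\label{M2}
\end{align}
In particular $\E[|\kappa||\kappa_j|]\le C$. Moreover,
\begin{equation}\label{M3}
|\E[u\kappa_j]|\le C\eta^{|j|}\|u\|,\qquad|\E[u\,\kappa_i\otimes\kappa_j]|\le C\eta^{j-i}\|u\|\quad(0\le i<j).
\end{equation}
\end{corollary}
The exponential decay of $\E[\kappa\otimes\kappa_j]$ was first proved in \cite{CD}.
\begin{proof}
Let $m\in\{2,4,8,\dots\}$ and $E_m:=\{m/2<|\kappa|\le m\}$. We claim that
\begin{align*}
\E[\min(|\kappa_j|,m);E_m]&\le Cm^{-3/2}\log m,\\
\E[\min(|\kappa_j|,m)^2;E_m]&\le C|j|m^{-1}\log m.
\end{align*}
By \eqref{reversal} we may assume $j\ge1$, and we may assume that $m$ is large. Then $E_m\subset\{\theta\asymp1/m\}$. By \eqref{disint}, this last set has measure $O(m^{-2})$ and disintegrates into flat beams. The first bound follows from \eqref{crude}.

For the second bound, apply Proposition \ref{cascade} to $H(x)=\min(|x|,m)^2/(2m)$. By \eqref{chain}, $\E[\min(d/\Theta_j,m)^2]\le C\theta^{-1}\log m$. Hence the conditional expectation of $\min(|\kappa_j|,m)^2$ is $O(jm\log m)$, which proves the claim.

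Multiplying by $m$ and summing over $m$ gives \eqref{M2}. It also gives \eqref{M1} on $\{|\kappa_j|\le|\kappa|\}$, and the other half of \eqref{M1} follows by stationarity.

Finally, $\kappa\one_{\{|\kappa|\le R\}}$ is centered and has norm $O(R)$. By (H3), \eqref{M1} and $\bar\mu(|\kappa|>y)=O(y^{-2})$, the two quantities in \eqref{M3} are at most
$$C\|u\|(R\eta^{|j|}+R^{-1})\quad\text{and}\quad C\|u\|(R^2\eta^{j-i}+R^{-1/2}\log R).$$
It suffices to take for $R$ a suitable exponential.
\end{proof}

\subsection{Duration of the cascade}
The next result is used only for Theorem \ref{MAIN01}.
\begin{proposition}\label{loglog}
Let $u$ be dynamically Lipschitz, centered, and H\"older continuous at each point of $\mathcal T$. Set $u_c:=|w_c|^{-1}\sum_{i=1}^ra_i\,u(x_i,e_c)$. Then, uniformly over the beams $B$ of type $c$ and angle $\theta$,
$$U(B):=\sum_{j\ge1}\int u\circ\bar T^j\,dB=\frac{u_c+u_{c^*}}2\,\log_2\log\frac1\theta+O(1).$$
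\end{proposition}
\begin{proof}
Let $\theta\le\theta_1$, and set $\mathfrak l(\theta):=\log_2\log(1/\theta)$ and $\epsilon(\theta):=1/\log(1/\theta)$. By Lemma \ref{reflection}, $\int u\circ\bar T\,dB=u_c+O(\theta^\delta)$ for some $\delta>0$.

Apply \eqref{equi} to $B$ and to the $B_s$, whose angles exceed $\theta$. Together with Lemma \ref{decomp}(i), this gives $|\int u\circ\bar T^j\,d\varrho|\le C\min(\sqrt\theta,\theta^{-2}\eta^j)$. The sum of these terms over $j$ is $O(\sqrt\theta\log(1/\theta))$. Thus
$$U(B)=u_c+\sum_sp_sU(B_s)+O(\epsilon(\theta)).$$
We have $\sum_sp_s=1+O(\sqrt\theta)$ and $\log(1/\theta_s)\asymp\log(1/\theta)$. So Lemma \ref{decomp}(ii) yields
$$\sum_sp_s\mathfrak l(\theta_s)=\mathfrak l(\theta)-1+O(\epsilon(\theta)),\qquad\sum_sp_s\epsilon(\theta_s)=2\epsilon(\theta)+O(\epsilon(\theta)^2).$$
Define
$$\tilde U(B):=U(B)-\frac{u_c+u_{c^*}}2\,\mathfrak l(\theta)-\frac{u_c-u_{c^*}}4 .$$
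Since the $B_s$ are of type $c^*$, there are $C_1$ and $\theta_2>0$ such that, for $\theta\le\theta_2$,
$$\Big|\tilde U(B)-\sum_sp_s\tilde U(B_s)\Big|\le C_1\epsilon(\theta),\qquad\sum_sp_s\epsilon(\theta_s)\ge\tfrac32\epsilon(\theta).$$
By \eqref{equi}, we can choose $C_2$ such that $|\tilde U(B)|\le C_2-2C_1\epsilon(\theta)$ whenever $\theta>\theta_2$. If $\theta\le\theta_2$ and this inequality holds for all the $B_s$, then the last display shows that it holds for $B$. Since $\theta_s\ge2\theta$, it holds for every beam by induction.
\end{proof}

\section{Expansion of the dominating eigenelements}\label{sec:eigen}
In this section $t\to0$. We write $L:=\log(1/|t|)$ and $N:=\lceil C_0L\rceil$, where $C_0\ge1$ is so large that $\eta^N\le|t|^4$ for all the rates $\eta$ above. Set
$$X_j:=e^{it\cdot\kappa_j}-1,\qquad\mathcal R_j:=X_j-it\cdot\kappa_j,\qquad R:=|t|^{-2}.$$
Since $|1+X_j|=1$, for any finite set of indices we have
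\begin{equation}\label{product}
\begin{split}
\Big|\prod_j(1+X_j)-1-\sum_jX_j\Big|&\le\sum_{i<j}|X_iX_j|,\\
\Big|\prod_j(1+X_j)-1-\sum_jX_j-\sum_{i<j}X_iX_j\Big|&\le\sum_{i<j<k}|X_iX_jX_k|.
\end{split}
\end{equation}
For distinct $i,j,k\in[0,N]$, we claim that
\begin{equation}\label{three}
\E|\mathcal R_j|\le C|t|^2L,\qquad\E|X_iX_j|\le C|t|^2,\qquad\E|X_iX_jX_k|\le C|t|^3L^3 .
\end{equation}
The first bound follows from the tail of $\kappa$, and the second from Corollary \ref{moments}. For the third, the event that one of the three flights exceeds $R$ has measure $O(|t|^4)$. Outside this event, suppose for instance that $|\kappa_i|$ is the largest. Then $|X_iX_jX_k|\le|t|^3|\kappa_i|(|\kappa_j|^2+|\kappa_k|^2)$, and \eqref{M2} applies.

\subsection{The eigenvalue}
\begin{proposition}\label{eigenvalue}
Uniformly over the integers $K\in[\log_2L,L]$,
$$\log\lambda_t=-\Psi(t)+\sum_{k=1}^K\beta_k(t)+O(|t|^3L^5).$$
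\end{proposition}
\begin{proof}
\emph{Step 1: reduction to one and two flights.} Write $F_n$ for $F_n(t;\one,\one)$. By \eqref{product} and \eqref{three}, $F_N=1+O(|t|^2L^2)$. By stationarity,
$$F_{N+1}-F_N=\E\Big[X_0\prod_{j=1}^N(1+X_j)\Big]=\E[X_0]+\sum_{j=1}^N\E[X_0X_j]+O(|t|^3L^5),$$
and this quantity is $O(|t|^2L)$. On the other hand, \eqref{FA} gives $F_{N+1}-F_N=(\lambda_t-1)F_N+O(|t|^4)$. Hence $\lambda_t-1=O(|t|^2L)$, and
\begin{equation}\label{step1}
\log\lambda_t=\E[X_0]+\sum_{j=1}^N\E[X_0X_j]+O(|t|^3L^5).
\end{equation}

\emph{Step 2: one flight.} By symmetry, $-\E[X_0]=\E[1-\cos(t\cdot\kappa)]$. By \eqref{disint}, for large $z$, the passage $c$ contributes the density $2\sigma_cz^{-3}+O(z^{-5})$ to the law of $Y$ at the point $ze_c$. So for functions $F$ of linear growth,
\begin{gather*}
\E[F(\kappa)]=\sum_c2\sigma_c\int_1^\infty F(ze_c)\frac{dz}{z^3}+\Lambda(F),\\
\Lambda(F):=\E[F(\kappa)-F(Y)]+\int F\,d\varsigma,
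\end{gather*}
where $\varsigma$ is a finite signed measure with $|\varsigma|(|x|>z)=O(z^{-4})$.

By \eqref{kappaY}, $D_0:=\Lambda(x^{\otimes2})$ is absolutely convergent. It equals the limit in the definition of $D$, because the events $\{|\kappa|\le z\}$ and $\{|Y|\le z\}$ differ by a set of measure $O(z^{-3})$.

Write $1-\cos s=s^2/2-\chi(s)$. Then $|\chi(s)|\le\min(s^2,s^4)$, and
$$\chi'(s)=\psi(s):=s-\sin s,\qquad|\psi(s)|\le\min(2|s|,|s|^3).$$
With $Y':=1+|Y|$, we get
$$|\Lambda(\chi(t\cdot x))|\le C|t|\,\E\big[\min(|t|Y',|t|^3Y'^3)\big]+O(|t|^4L)=O(|t|^3).$$
Two integrations by parts, and the expansion of the cosine integral, give
$$2\int_1^\infty(1-\cos sz)\frac{dz}{z^3}=s^2\log\frac1{|s|}+\Big(\frac32-\gamma_{\rm E}\Big)s^2+O(s^4).$$
Therefore
\begin{equation}\label{step2}
-\E[X_0]=\sum_c\sigma_c(t\cdot e_c)^2\log\frac1{|t\cdot e_c|}+\frac12\big(D_0+(3-2\gamma_{\rm E})\Sigma_\infty^2\big)*t^{\otimes2}+O(|t|^3).
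\end{equation}

\emph{Step 3: two flights.} Let $1\le j\le N$. Expand $X_0X_j=(it\cdot\kappa+\mathcal R_0)(it\cdot\kappa_j+\mathcal R_j)$. By \eqref{reversal}, $(\kappa,\kappa_j)$ has the law of $(-\kappa_j,-\kappa)$. So the two cross terms have conjugate expectations, and
$$\E[X_0X_j]=-\E[(t\cdot\kappa)(t\cdot\kappa_j)]+2\,\E[\psi(t\cdot\kappa)\,t\cdot\kappa_j]+\E[\mathcal R_0\mathcal R_j].$$
We have $|\mathcal R_i|\le\min(2|t||\kappa_i|,|t|^2|\kappa_i|^2)$. If $\max(|\kappa|,|\kappa_j|)>R$, use the linear bound for both factors, together with \eqref{M1}. Otherwise use the linear bound for the longer flight and the quadratic bound for the shorter one, together with \eqref{M2}. This gives $\E|\mathcal R_0\mathcal R_j|=O(|t|^3L^3)$.

We now compute the middle term. Let $H(x)$ be $t\cdot x/|t|$ truncated to $[-R,R]$, and put $s_c:=t\cdot e_c$. We make the following replacements.
\begin{itemize}
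\item Replace $t\cdot\kappa_j$ by $|t|H(\kappa_j)$. By \eqref{M1}, the error is $O(|t|^3L)$.
\item Replace $\psi(t\cdot\kappa)$ by $\psi(t\cdot Y)$. On $\{Y=0\}$ the error is $O(|t|^4)$. Elsewhere, since $|\psi'(s)|\le|s|$, the two values differ by $O(|t|^2/\theta)$. By \eqref{disint} and \eqref{crude}, the error is $O(|t|^3L)$.
\end{itemize}
We are left with
$$\sum_c\frac{|w_c|}{\mathfrak p}\int_0^{\theta_0}\psi(d_cs_c/\theta)\Big(|t|\int H(\kappa_j)\,dB_{c,\theta}\Big)\sin\theta\,d\theta .$$
By \eqref{chain}, removing the truncation in $\E[H(d_ce_c/\Theta_j)]$ costs at most
$$C\min\big(\theta^{-1/2},(\theta R)^{-1}\big)\le C\theta^{-3/4}|t|.$$
So Proposition \ref{cascade} gives
$$|t|\int H(\kappa_j)\,dB_{c,\theta}=d_cs_c\,\gamma_{c,j}\,\theta^{-2^{-j}}+O\big(|t|L^2+|t|^2\theta^{-3/4}\big).$$
The first error contributes $O(|t|^3L^2)$, since $\int_0^\infty|\psi(d_cs_c/\theta)|\,\theta\,d\theta=O(|t|^2)$. The second contributes $O(|t|^3)$, since $|\psi(d_cs_c/\theta)|\le C|t|/\theta$.

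In the main term, replace $\sin\theta$ by $\theta$ and extend the integral to $(0,\infty)$. As $|\psi(s)|\le|s|^3$, this costs $O(|t|^4)$. The change of variable $s=d_c|s_c|/\theta$ then gives exactly $\beta_j(t)$. Thus
\begin{equation}\label{step3}
\E[X_0X_j]=-\E[(t\cdot\kappa)(t\cdot\kappa_j)]+\beta_j(t)+O(|t|^3L^3).
\end{equation}

To conclude, insert \eqref{step2} and \eqref{step3} in \eqref{step1}. By \eqref{M3}, the sum of the covariances can be extended to all $j\ge1$, and this completes $\Psi$. For $K<k\le N$ we have $\beta_k(t)=O(|t|^{3-1/L})=O(|t|^3)$, so these terms go into the remainder.
\end{proof}

\subsection{The eigenprojector}
The first order term below also appears in \cite{PT}. We need a remainder that is almost quadratic.
\begin{proposition}\label{projector}
For dynamically Lipschitz $u$ and $v$,
\begin{align*}
A_t(u,\one)&=\E[u]+it\cdot\sum_{j\ge0}\E[u\kappa_j]+O(|t|^2L^2\|u\|),\\
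A_t(\one,v)&=\E[v]+it\cdot\sum_{j\le-1}\E[v\kappa_j]+O(|t|^2L^2\|v\|).
\end{align*}
If $u$ is as in Proposition \ref{loglog}, then
\begin{equation}\label{even}
\tfrac12\big(A_t(u,\one)+A_{-t}(u,\one)\big)=-\big(\Sigma^+(u)*t^{\otimes2}\big)L\log_2L+O(|t|^2L).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{FA},
$$A_t(u,v)=\lambda_t^{-N}F_N(t;u,v)+O(|t|^4\|u\|\|v\|),\qquad\lambda_t^{-N}=1+O(|t|^2L^2).$$
By \eqref{product} and \eqref{three}, $e^{it\cdot S_N}=1+it\cdot S_N+O(|t|^2L^2)$ in $L^1$. With \eqref{M3}, this proves the first two formulas.

Now let $u$ be as in Proposition \ref{loglog}. Then $F_N(t;u,\one)=O(|t|)$, so
$$A_t(u,\one)=\sum_{0\le j<N}\E[uX_j]+\sum_{0\le i<j<N}\E[uX_iX_j]+O(|t|^3L^6).$$
Split according to whether $\max(|\kappa_i|,|\kappa_j|)$ exceeds $|t|^{-2/3}$. Corollary \ref{moments} gives
$$\E|X_iX_j+(t\cdot\kappa_i)(t\cdot\kappa_j)|=O(|t|^{7/3}L).$$
By \eqref{M3}, the double sum is therefore $O(|t|^2L)$.

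Let $u':=u\circ\iota$. By \eqref{reversal}, the even part of the single sum is
$$-\E\Big[(1-\cos(t\cdot\kappa))\sum_{j=1}^Nu'\circ\bar T^j\Big].$$
Replacing $\kappa$ by $Y$ costs $O(N|t|^2)$, and so does discarding $\{\theta<|t|\}$. For $\theta\ge|t|$, \eqref{equi} and Proposition \ref{loglog} give
$$\sum_{j=1}^N\int u'\circ\bar T^j\,dB_{c,\theta}=\frac{u'_c+u'_{c^*}}2\log_2\log\frac1\theta+O(1).$$
In this range we also have
\begin{gather*}
(1-\cos(d_cs_c/\theta))\sin\theta=\frac{d_c^2s_c^2}{2\theta}+O(|t|^2\theta+|t|^4\theta^{-3}),\\
\int_{|t|}^{\theta_0}\log_2\log\frac1\theta\,\frac{d\theta}\theta=L\log_2L+O(L).
\end{gather*}
By \eqref{disint}, the even part equals $-\sum_c\sigma_cu'_cs_c^2\,L\log_2L+O(|t|^2L)$.

Finally, $u'(x_i,e_c)=u(x_i,-e_c)$, and $a_i=\tau_x$ for $x=(x_i,-e_c)$. Hence $\sum_c\sigma_cu'_ce_c^{\otimes2}=\Sigma^+(u)$.
\end{proof}

\section{Proofs of our main results}\label{sec:proofs}
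By Proposition \ref{eigenvalue}, $\log\lambda_t=-\Psi(t)+O(|t|^{5/2})$. Decrease $b$ so that $0<\lambda_t\le e^{-\Psi(t)/2}$ for $|t|\le b$. By \eqref{domination} in the appendix, for $s,q\ge0$,
\begin{equation}\label{size}
\int_{|t|\le b}|t|^sL^q\big(\lambda_t^n+e^{-n\Psi(t)}\big)\,dt=O(\an^{-2-s}\log^qn).
\end{equation}
\begin{lemma}\label{integration}
Let $s\ge0$. Uniformly over the functions $h$ with $|h(t)|\le|t|^s$,
$$\frac1{(2\pi)^2}\int_{|t|\le b}h(t)\lambda_t^n\,dt=\sum_{k=0}^{k_n}I_{k,n}(h)+O\big(n^{-(3+s)/2}\log^3n\big).$$
\end{lemma}
\begin{proof}
On both sides, the region $|t|<1/n$ contributes $O(n^{-2-s})$, and the region $|t|>n^{-2/5}$ contributes less than any power of $n$. In the remaining region, Proposition \ref{eigenvalue} applies with $K=k_n$, and $n\sum_{k\le k_n}\beta_k(t)=O(n|t|^{5/2})$ is bounded. Hence
$$\lambda_t^n=e^{-n\Psi(t)}\Big(1+n\sum_{k=1}^{k_n}\beta_k(t)+O\big(n|t|^3L^5+n^2|t|^5\big)\Big).$$
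We conclude by \eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
By Proposition \ref{projector}, $A_t(\one,\one)=1+O(|t|^2L^2)$. With \eqref{rankone}, this gives
$$A_t(u,v)=\E[u]\,\E[v]+O(|t|\|u\|\|v\|).$$
Summing over the cells, we get $A_t(f^t,g^{-t})=\int_Mf\,d\nu\int_Mg\,d\nu+O(|t|)$. In \eqref{key}, the error $O(|t|)$ contributes $O(\an^{-3})$ by \eqref{size}. The first assertion now follows from Lemma \ref{integration} with $h=1$. The second follows in the same way from Fourier inversion, with $h(t)=e^{-it\cdot\ell}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Proposition \ref{integrals} gives
$$I_{K,n}(1)\sim\Phi(0)\,\E[\beta_K(Z)]\,n\,\an^{-5+2^{-K}},$$
and $\beta_K>0$ away from $0$. By \eqref{size}, the terms with $K<k\le k_n$ add up to $O(k_n\,n\,\an^{-5+2^{-K-1}})$. This sum and the remainder in Theorem \ref{MAIN} are both $o(I_{K,n}(1))$.
\end{proof}

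\begin{proof}[Proof of Theorem \ref{MAIN00}]
If $\|f\|_{[2]}+\|g\|_{[2]}<\infty$, Proposition \ref{projector} gives
\begin{equation}\label{Af}
\begin{split}
A_t(f^t,\one)&=\int_Mf\,d\nu+it\cdot\mathfrak B_1^+(f)+O(|t|^2L^2),\\
A_t(\one,g^{-t})&=\int_Mg\,d\nu-it\cdot\mathfrak B_1^-(g)+O(|t|^2L^2).
\end{split}
\end{equation}
When both integrals vanish, \eqref{rankone} yields $A_t(f^t,g^{-t})=h(t)+O(|t|^3L^2)$. The expansion follows from \eqref{key}, \eqref{size} and Lemma \ref{integration}.

The terms with $k\ge1$ add up to $O(k_n\,n^{-9/4})$. The limit is then given by Proposition \ref{integrals}, since $\E[Z^{\otimes2}]=\Sigma_\infty^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN01}]
By \eqref{rankone} and \eqref{Af},
$$A_t(f^t,g^{-t})=A_t(f^t,\one)\int_Mg\,d\nu+O(|t|^2).$$
Since $A_t(f_\ell,\one)=\E[f_\ell]+O(|t|\|f_\ell\|)$, we also have
$$A_t(f^t,\one)=A_t(\bar f,\one)+it\cdot\sum_\ell\ell\,\E[f_\ell]+O(|t|^2).$$
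As $\lambda$ is even, only the even part of the integrand contributes to \eqref{key}. By \eqref{even} and \eqref{size},
$$C_n(f,g)=-\frac{\int_Mg\,d\nu}{(2\pi)^2}\int_{|t|\le b}\lambda_t^n\,\big(\Sigma^+(\bar f)*t^{\otimes2}\big)L\log_2L\,dt+O\Big(\frac1{n^2\log n}\Big).$$
As before, we may restrict the integral to $n^{-1}\le|t|\le n^{-2/5}$. There, with $y=\an t$,
$$L\log_2L=\tfrac12\log n\,\log_2\log n+O\big((1+|\log|y||)\log n\big).$$
By \eqref{domination}, this error contributes $O(1/(n^2\log n))$. Finally, Lemma \ref{integration} and Proposition \ref{integrals} give
$$\frac1{(2\pi)^2}\int_{|t|\le b}\lambda_t^n\,\Sigma^+(\bar f)*t^{\otimes2}\,dt=\frac{\Phi(0)}{(n\log n)^2}\Big(\Sigma_\infty^{-2}*\Sigma^+(\bar f)+O\Big(\frac{\log\log n}{\log n}\Big)\Big),$$
which ends the proof.
\end{proof}

\appendix
\section{About the integrals $I_{k,n}$}\label{sec:app}
Put $t=y/\an$. For $|t|\le b$, we have
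$$n\Psi(t)\asymp|y|^2\,\frac{\log(\an/|y|)}{\Ln},\qquad\log\an=\frac{\Ln}2 .$$
If $|y|\le\an^{1/2}$, this is at least a constant times $|y|^2$. If $\an^{1/2}\le|y|\le b\an$, it is at least a constant times $|y|^2/\Ln$, hence at least a constant times $|y|$. So there is $\delta>0$ such that
\begin{equation}\label{domination}
e^{-n\Psi(y/\an)/2}\le Ce^{-\delta|y|}\qquad(|y|\le b\an).
\end{equation}
\begin{proof}[Proof of Proposition \ref{integrals}]
The definitions of $\Psi$ and $\Ln$ give the exact identity
$$n\Psi(y/\an)=\frac12\Sigma_\infty^2*y^{\otimes2}+\frac{\Psi(y)}{\Ln}.$$
Hence
$$I_{0,n}(h)=\frac1{(2\pi)^2\an^{2+s}}\int_{|y|\le b\an}h(y)\,e^{-\frac12\Sigma_\infty^2*y^{\otimes2}}\,e^{-\Psi(y)/\Ln}\,dy.$$
By \eqref{domination}, the region $|y|>\Ln^{1/3}$ contributes less than any power of $1/\Ln$ to this integral. On the remaining region $\Psi(y)/\Ln$ is bounded, so we may expand the last exponential with remainder $O(|\Psi(y)|^J\Ln^{-J})$. Extending the resulting Gaussian integrals to $\RR^2$ gives the formula.
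\end{proof}

\end{document}
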